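\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\hM}{\widehat{M}}

\begin{document}
\title{Eguchi--Hanson singularities on a closed four-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Ricci flow on $S^2\times S^2$ that forms a singularity modeled on the Eguchi--Hanson space at a finite time $T$. Its curvature blows up faster than every power of $(T-t)^{-1}$. This answers a question of Appleton, whose examples are non-compact. We also prove his conjecture that those examples are not isolated singularities. Both on $S^2\times S^2$ and in his examples, the Eguchi--Hanson space, the flat cone $\R^4/\Z_2$, the $\Z_2$ quotient of the Bryant soliton and the cylinder $\R\times\R P^3$ all occur as blow-up limits, and we determine which scale produces which limit.
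\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Our principal result is the following.
\begin{center}
\parbox{0.8\linewidth}{\textit{There is a Ricci flow on the closed manifold $S^2\times S^2$ whose first singularity is modeled on the Eguchi--Hanson space.}}
\end{center}
The singularity has three layers. An Eguchi--Hanson bubble sits at the orbifold point of a Bryant soliton modulo $\Z_2$, which in turn caps off a shrinking cylinder. The curvature of the soliton drives the collapse of the bubble, at a speed exceeding every power law. The same analysis applies to the non-compact flows of Appleton \cite{App}.
\begin{center}
\parbox{0.8\linewidth}{\textit{In every one of Appleton's Eguchi--Hanson singularities, all four of the blow-up limits allowed by his classification occur.}}
\end{center}

\subsection{Background}
A singularity of the Ricci flow $\partial_tg=-2Ric$ at time $T<\infty$ is of Type I if $(T-t)|Rm|$ stays bounded, and of Type II otherwise. Appleton \cite{App} found Type II singularities on $T^*S^2$ whose model is the Ricci-flat Eguchi--Hanson metric. He limited their blow-up limits to the four spaces named in the abstract, and conjectured that the soliton and the cylinder do appear \cite[Conjecture 1]{App}; see also \cite[\S5.2]{Bam}. He further asked whether such a singularity can form on a closed four-manifold \cite[Question 1]{App}, and proposed looking for it in a one-parameter family of metrics on $S^2\times S^2$.

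Closed flows with Eguchi--Hanson bubbles were constructed by Brendle and Kapouleas \cite{BK} and by Deruelle and Ozuch \cite{DO}. These degenerate as $t\to\pm\infty$, not in finite time. On closed K\"ahler surfaces all finite-time singularities are of Type I \cite{CCHZ}. Type II singularities on spheres were obtained by Gu and Zhu \cite{GZ}, and with power-law rates by Angenent, Isenberg and Knopf \cite{AIK}. In high dimensions Stolarski \cite{Sto} found closed examples with arbitrarily large exponents. We know of no earlier closed four-dimensional flow with a Ricci-flat singularity model, nor of a closed flow whose curvature outgrows all powers of $(T-t)^{-1}$.

\subsection{Overview of setup}
Let $M_k$ be the total space of $O(-k)\to\mathbb{C}P^1$. We call its zero section $S^2_o$ the \emph{tip} and fix $o\in S^2_o$. We consider $U(2)$-invariant metrics
\begin{equation}\label{metric}
g=ds^2+a^2\,\omega\otimes\omega+b^2\,\pi^*g_{FS},
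\end{equation}
where $s$ is the distance from the tip and $\omega\otimes\omega+\pi^*g_{FS}$ is the unit round metric on $S^3/\Z_k$. Smoothness means that $a$ is odd and $b$ is even in $s$, with $a_s(0)=k$ and $b(0)>0$. We write $b_0(t)=b(o,t)$.

Let $\hM$ be the double of the disc bundle in $M_2$. It is an $S^2$-bundle over $S^2$ with a section of even self-intersection, so $\hM\cong S^2\times S^2$. All our metrics on $\hM$ are invariant under $U(2)$ and under the reflection that swaps the two halves. The fixed set of the reflection is the \emph{equator}. We let $\Omega$ be the closed half containing $o$; on $M_2$ we set $\Omega=M_2$.

Appleton's class $\mathcal I$ consists of the complete metrics \eqref{metric} on $M_k$ with bounded curvature and positive injectivity radius for which
\[
a\le b,\qquad 0\le b_s\le a/b,\qquad a_s\ge0,\qquad \sup\,(a_s+|bb_{ss}|)<\infty .
\]
An \emph{Appleton flow} is a maximal Ricci flow on $M_k$, $k\ge2$, with $g(0)\in\mathcal I$ and $\sup b(\cdot,0)<\infty$.

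\subsection{Precise statement of results}

\begin{thm}[Closed example]\label{thm:closed}
There is a Ricci flow $g(t)$, $t\in[0,T)$, $T<\infty$, on $\hM\cong S^2\times S^2$ such that $b_0(t)\to0$ and the pointed flows
\[
\big(\hM,\;b_0(t)^{-2}g(t+b_0(t)^2\tau),\;o\big),\qquad\tau\le0,
\]
converge smoothly, as $t\to T$, to the stationary Eguchi--Hanson metric. For every $N$ we have $(T-t)^N\max|Rm_{g(t)}|\to\infty$ as $t\to T$.
\end{thm}

\begin{thm}[Blow-up limits]\label{thm:limits}
Let $g(t)$ be the flow constructed for Theorem \ref{thm:closed}, or any Appleton flow on $M_2$. For $t$ near $T$ the quantity
$\lambda(t)=\big(-\tfrac14\partial_t\log b_0\big)^{-1/2}$
is well defined, and
\[
b_0(t)/\lambda(t)\to0,\qquad \lambda(t)^2/(T-t)\to0\qquad\text{as }t\to T.
\]
Moreover $\sup|Rm_{g(t)}|$ is comparable to $b_0(t)^{-2}$ and outgrows every power of $(T-t)^{-1}$.

Let $t_i\to T$ and $p_i\in\Omega$, with $r_i=b(p_i,t_i)\to0$. Then the flows $r_i^{-2}g(t_i+r_i^2\tau)$, $\tau\le0$, based at $p_i$, subconverge up to scale to
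\begin{enumerate}[label=(\roman*)]
\item the Eguchi--Hanson space, if $r_i/b_0(t_i)$ is bounded;
\item the flat cone $\R^4/\Z_2$, if $r_i/b_0(t_i)\to\infty$ and $r_i/\lambda(t_i)\to0$;
\item the Bryant soliton modulo $\Z_2$, if $r_i/\lambda(t_i)$ has a limit in $(0,\infty)$;
\item the shrinking cylinder $\R\times\R P^3$, if $r_i/\lambda(t_i)\to\infty$.
\end{enumerate}
The convergence is smooth away from the orbifold point. For every sequence $t_i\to T$, each of the four cases occurs for suitable $p_i$. Case (iv) occurs at the Type I scale, with $r_i^2/(T-t_i)\to4$.
\end{thm}

This proves \cite[Conjecture 1]{App}. The next theorem proves, for all $k\ge2$, the assertion of \cite[Conjecture 2]{App} that these singularities are not isolated. It also shows that the singular region of an Appleton flow is the whole manifold, so Theorem \ref{thm:closed} cannot be obtained by cutting such a flow off.

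\begin{thm}[The singularity is global]\label{thm:global}
For every Appleton flow on $M_k$, $k\ge2$, we have $\sup b(\cdot,t)^2/(T-t)\to4$ as $t\to T$. The curvature is unbounded in time at every point of $M_k$, and the shrinking cylinder $\R\times S^3/\Z_k$ is a blow-up limit at the Type I scale.
\end{thm}

\subsection{Outline of paper and proofs}
In Section \ref{sec:prelim} we divide two of Appleton's scale-invariant quantities by $a^2$. The resulting functions $V$ and $S$ vanish on the Eguchi--Hanson space and satisfy a parabolic system with bounded coefficients and quadratic right-hand side. Their supremum $\K$ therefore measures the curvature of the ambient orbifold while ignoring the bubble. The bubble obeys the exact law $\partial_t\log b_0=-4V(o)$. This is a counterpart of the approximate evolution law for the gluing parameter found in \cite{DO}.

Section \ref{sec:bound} gives a priori estimates when the bubble is small compared with $\K^{-1/2}$. Section \ref{sec:far} shows that far from the bubble the flow is round and concave. There we use Appleton's method of passing to a limit in which an infimum is attained.

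Section \ref{sec:bryant} contains the main step. At the scale $\K^{-1/2}$ the flow is close to a steady soliton, so $\K$ varies slowly while $b_0$ decays exponentially. Thus a small bubble becomes relatively smaller. Section \ref{sec:limits} deduces the description of blow-up limits.

In Section \ref{sec:closed} we glue small bubbles into a family of orbifold metrics that runs from a convex shape to a dumbbell, and select a threshold parameter. The threshold idea is due to Hamilton \cite{Ham95} and was carried out on spheres in \cite{GZ}. The threshold flow is not monotone, so Appleton's classification of ancient flows does not apply to it; Section \ref{sec:bryant} takes its place. Section \ref{sec:noncompact} treats Appleton flows.

\subsection{Further questions}
We do not determine the exact blow-up rate, and we prove nothing about perturbations that break the symmetry. For $k\ge3$ we do not identify the limit at the tip. Appleton expects it to be the steady soliton he constructed on $M_k$, whose uniqueness was recently proved; see \cite{DW,Law}.

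\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Time derivatives are taken at a fixed point of the manifold. We write $p\le p'$ if $s(p)\le s(p')$. The letters $c,C$ denote positive constants that may change from line to line, and we pass to subsequences without comment. Put
\[
q=\frac{a^2}{b^2},\qquad E=1-q,\qquad w=\frac{bb_s}{a},\qquad P=a_s-qw .
\]
These are smooth scale-invariant functions, with $b_s=\sqrt q\,w$ and $bq_s=2\sqrt q\,P$. In the natural orthonormal frame the curvature components are \cite[\S2.3]{App}
\begin{equation}\label{curv}
\begin{gathered}
R_{0101}=-\frac{a_{ss}}a,\qquad R_{0202}=R_{0303}=-\frac{b_{ss}}b,\qquad R_{1212}=R_{1313}=\frac{q-a_sw}{b^2},\\
R_{2323}=\frac{4-3q-qw^2}{b^2},\qquad R_{0231}=R_{0312}=-\tfrac12R_{0123}=\frac P{b^2}.
\end{gathered}
\end{equation}
For $k=2$ define
\[
V=\frac{1-w}{b^2},\qquad S=\frac{2E-P}{a^2},\qquad \K(t)=\sup_\Omega\max(|V|,|S|),\qquad\beta(t)=\K\, b_0^2 .
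\]
In the notation of \cite{App}, $a^2V=-Qy$ and $a^2S=T_2$. Both $V$ and $S$ are smooth on $\Omega$, because $2E-P$ vanishes at the tip. We have
\begin{equation}\label{as}
a_s=2-q-a^2(V+S).
\end{equation}
Hence $V=S=0$ is the system $b_s=a/b$, $a_s=2-q$, which characterizes the Eguchi--Hanson metric \cite[\S4]{App}.

\subsection{Evolution equations}
Let
\[
L=\partial_{ss}+\Big(2\frac{b_s}b-\frac{a_s}a\Big)\partial_s,\qquad \D=\partial_{ss}+\Big(3\frac{a_s}a+2\frac{b_s}b\Big)\partial_s .
\]
The following equations are discussed in Appendix \ref{app}:
\begin{align}
(\partial_t-L)a_s&=qb^{-2}\big[8qw-(6+2w^2)a_s\big],\label{eas}\\
(\partial_t-L)(qw)&=qb^{-2}\big[4a_s+w(8-10q-2qw^2)\big],\label{eqw}\\
(\partial_t-L)q&=qb^{-2}\big[4wP+8E\big],\label{eq}\\
(\partial_t-L)P&=-qb^{-2}\big[(10+2w^2)P+8wE\big],\label{eP}\\
\partial_tw&=w_{ss}+\Big(3\frac{a_s}a-2\frac{b_s}b\Big)w_s+\frac2{b^2}(1-w^2)(2a_s-qw).\label{ew}
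\end{align}
In \eqref{eq} the term $4qwP/b^2$ equals $2(b_s/b)q_s$, so it is of first order. The system on which the paper rests is
\begin{equation}\label{eVS}
\begin{aligned}
(\partial_t-\D)V&=qV\big(4S+(4+2w)V\big),\\
(\partial_t-\D)S&=4EV^2-2q(3-w)VS.
\end{aligned}
\end{equation}
At the tip, $\D$ and the spatial operator in \eqref{ew} act on smooth invariant functions as $4\partial_{ss}$. So the maximum principle for \eqref{ew} and \eqref{eVS} needs no boundary condition there. Further,
\begin{gather}
(\partial_t-\Delta)b^2=-8+4q-4qw^2,\qquad(\partial_t-\D)b^2=-8+4q-4qw^2-4a_sw,\label{eb}\\
\partial_tb_0^2=4k\,w(o)-8,\qquad\text{so that}\quad\partial_t\log b_0=-4V(o)\ \text{ if }k=2.\label{eb0}
\end{gather}

Call a flow \emph{round} if $q\equiv1$. Then $w=b_s$. With $Y=-bb_{ss}$ and $G=1-w^2-Y$, a round flow satisfies
\begin{equation}\label{eround}
\begin{aligned}
b^2\big(\partial_t-\partial_{ss}+\tfrac wb\partial_s\big)Y&=2Y^2-4w^2Y+4w^2(1-w^2),\\
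b^2\big(\partial_t-\partial_{ss}+\tfrac wb\partial_s\big)G&=-8w^2G,\\
\partial_tb^2&=-2Y-4(1-w^2).
\end{aligned}
\end{equation}

\subsection{Results quoted from the literature}
We use Shi's local derivative estimates \cite{Shi}, Hamilton's trace Harnack inequality \cite{Ham93}, and the continuous dependence of closed Ricci flows on their initial data \cite{BGI}. We also use the following statements.

\begin{enumerate}[label=(Q\arabic*)]
\item\label{pseudo} (Pseudolocality \cite[\S10.3]{Per}, \cite{Lu}.) For $v>0$ there is $\tau>0$ with the following property. Suppose that a closed Ricci flow has $|Rm|\le r^{-2}$ on $B(p,r)$ and $\operatorname{vol}B(p,r)\ge vr^4$ at time $t_1$. Then $|Rm|(p,t)\le(\tau r^2)^{-1}$ for $t\in[t_1,t_1+\tau r^2]$, as long as the flow exists.
\item\label{remov} (\cite[Appendix B]{App}.) A rotationally symmetric Ricci flow of bounded curvature on $(\R^4\setminus\{0\})\times[t_1,t_2]$, with $b\to0$ at the origin at every time, extends smoothly to $\R^4\times(t_1,t_2]$.
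\item\label{BN} (Brendle--Naff \cite{BN}.) Consider a complete, non-compact, non-flat ancient flow of dimension at least four with bounded curvature, which is $\kappa$-non-collapsed, uniformly PIC and weakly PIC2. It is a shrinking cylinder, a quotient of one, or the Bryant soliton.
\end{enumerate}
In dimension four, the two curvature conditions in \ref{BN} hold if the Weyl tensor vanishes, the curvature operator is non-negative and $R>0$. The last two statements are needed only in Section \ref{sec:noncompact}.
\begin{enumerate}[resume,label=(Q\arabic*)]
\item\label{Aflow} (\cite[Theorems 7.5, 8.1, 10.1, Lemma 7.9, Corollary 11.2]{App}.) An Appleton flow stays in $\mathcal I$ and satisfies $T<\infty$, $b_0\to0$ and $|Rm|\le Cb^{-2}$. Along some sequence $t_i\to T$, the rescalings by $b_0(t_i)^{-2}$ at $o$ converge to an ancient flow on $M_k$ that lies in $\mathcal I$ and is $\kappa$-non-collapsed at all scales. If $k=2$, every such sequence of rescalings subconverges to the Eguchi--Hanson metric. The warping functions converge smoothly.
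\item\label{Aanc} (\cite[Theorem 9.1, Proposition 8.3]{App}.) The ancient flow in \ref{Aflow} satisfies $a_s\ge2E$ and $a_s\ge qw-E$. Its rescalings by $b^{-2}$ at any sequence of spacetime points subconverge smoothly on a backward parabolic neighborhood of fixed size.
\end{enumerate}

\section{Preserved conditions and a curvature bound}\label{sec:bound}

\begin{lem}\label{lem:pres}
Ricci flow on $\hM$ preserves each of the following conditions:
\begin{enumerate}
\item $q\le1$ and $|w|\le1$;
\item condition (1) together with $|P|\le2$;
\item $a_s\ge0$ and $w\ge0$ on $\Omega$.
\end{enumerate}
Under (1), the functions $b_0$ and $\sup b^2+4t$ are non-increasing. In particular $T<\infty$ and $\sup b^2\ge4(T-t)$. These last conclusions also hold for Appleton flows on $M_2$.
\end{lem}
\begin{proof}
Apply the maximum principle to \eqref{eq}, and to \eqref{ew} read as a linear equation for $1-w$ or $1+w$. This gives (1). For (2), note that $|P|=2$ at the two tips, and that the right side of \eqref{eP} has the sign of $-P$ where $|P|>2$. For (3), equations \eqref{eas} and \eqref{eqw} form a linear system for $(a_s,qw)$ with bounded zeroth-order coefficients and non-negative off-diagonal entries. Its boundary values are $(2,0)$ at the tip and $(0,0)$ at the equator. The remaining claims follow from \eqref{eb} and \eqref{eb0}.
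\end{proof}

\begin{lem}[The core]\label{lem:core}
Let $g$ be a complete metric on $M_2$ or $\hM$ with $q\le1$, $|w|\le1$ and $0<\beta\le\frac1{128}$.
\begin{enumerate}
\item The set $\{\K b^2<1\}\cap\Omega$ has the form $\{s<s_0\}$, and $w>0$ on it. Hence $b\ge b_0$ everywhere. On the equator of $\hM$ we have $b\ge\K^{-1/2}\ge11b_0$.
\item On $\{\K b^2\le\frac14\}\cap\Omega$ we have
\[
w\ge\tfrac34,\qquad a_s\ge\tfrac12,\qquad |E-b_0^4/b^4|\le2\K b^2 .
\]
Hence $b\ge\frac12\min(s,\K^{-1/2})$ on $\Omega$.
\item Suppose the hypotheses hold along a flow whose curvature is bounded on compact time intervals. Then for $c\le\frac78$ the condition that $q\ge c$ on $\{b\ge2b_0\}$ is preserved.
\end{enumerate}
\end{lem}
\begin{proof}
We have $w\ge1-\K b^2$. So $b$ is strictly increasing wherever $\K b^2<1$, and $w=0$ on the equator. This gives (1).

In (2), the bound on $w$ is clear and the bound on $a_s$ follows from \eqref{as}. Using $b$ as a coordinate, we compute
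\[
\frac{d}{db}(b^4E)=\frac{2b^3}{w}(2wE-P)=\frac{2b^3}{w}\big(a^2S-2Eb^2V\big).
\]
The right side is at most $8\K b^5$ in absolute value. Integrating from the tip gives the bound on $E$. The last claim in (2) follows from $b\ge a$ and (1).

For (3), part (2) gives $E\le\frac1{16}+8\beta\le\frac18$ where $b=2b_0$. Now apply the minimum principle to \eqref{eq} on $\{b\ge2b_0\}$.
\end{proof}

\begin{thm}[Curvature bound]\label{thm:curv}
Suppose that a flow on $\hM\times[0,t_1]$ satisfies $q\le1$, $|w|\le1$, $|P|\le2$ and $\beta\le\frac1{128}$, and that $q\ge\frac78$ on $\{b\ge2b_0\}$. Then $|Rm|\le C(b^{-2}+t^{-1})$ for a universal constant $C$.
\end{thm}
\begin{proof}
Let $D$ be the maximum of $|Rm|\min(b^2,t)$, attained at $(p,t)$ with $p\in\Omega$. Suppose that $D$ is large, and rescale so that $|Rm|(p,t)=1$. Then $b(p,t)^2\ge D$ and $t\ge D$.

We have $|b_s|\le1$ and $|\partial_t\log b|\le C|Rm|$. By continuity it follows that $b^2\ge D/2$ and $|Rm|\le2$ on $B_{g(t)}(p,1)\times[t-c,t]$. Shi's estimates then bound $\nabla Rm$ near $(p,t)$.

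Since $|a_s|\le3$, all components in \eqref{curv} other than $a_{ss}/a$ and $b_{ss}/b$ are $O(1/D)$ there. The frame is parallel along radial geodesics, and $\Omega$ has radial length at least $c\sqrt D$ by Lemma \ref{lem:core}(1). So there is a radial segment $J\subset\Omega$ of length $c$, with endpoint $p$, on which $a_{ss}/a$ or $b_{ss}/b$ has a fixed sign and absolute value at least $c$.

If it is $b_{ss}/b$, then $b_s$ changes by at least $c\sqrt D$ along $J$, contrary to $|b_s|\le1$. If it is $a_{ss}/a$, then
\begin{equation}\label{osc}
c\int_Ja\,ds\le\operatorname{osc}_Ja_s\le6 .
\end{equation}
Hence $a\le C$ and $q\le C/D$ on $J$. This forces $b<2b_0$ on $J$, so $b_0^2\ge D/8$ and $\K\le1/D$. By \eqref{as} we get $|a_s-2|\le C/D$ on $J$. Then $\int_Ja\,ds\ge c$ while $\operatorname{osc}_Ja_s\le C/D$, which contradicts \eqref{osc}.
\end{proof}

\section{Limits away from the bubble}\label{sec:far}

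A metric on $\hM$ is \emph{strictly monotone} if $a_s>0$ and $w>0$ on $\Omega$ away from the equator, and $a_{ss}<0$ and $b_{ss}<0$ on the equator. This is an open condition in the smooth topology.

\begin{definition}\label{def:controlled}
A flow on $M_2$ or $\hM$ is \emph{$\Lambda$-controlled} if the following hold at all times.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $q\le1$, $|w|\le1$ and $|Rm|\le\Lambda b^{-2}$.
\item\label{C2} $0<\beta\le\frac1{128}$, and $q\ge\Lambda^{-1}$ on $\{b\ge2b_0\}$.
\item\label{C3} $b(p)\le\Lambda b(p')$ whenever $p\le p'$ in $\Omega$.
\item\label{C4} On $M_2$, the metric is complete and $w\ge0$. On $\hM$, it is not strictly monotone.
\end{enumerate}
A sequence of $\Lambda$-controlled flows $g_i(t)$, $t\in[-A_i,0]$, is \emph{degenerating} if $\sup_t\beta_i(t)\to0$ and $A_i\K_i(0)\to\infty$. A sequence of points $(p_i,t_i)$, indexed by any subsequence, is \emph{far} if
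\[
b(p_i,t_i)/b_0(t_i)\to\infty\qquad\text{and}\qquad(t_i+A_i)/b(p_i,t_i)^2\to\infty .
\]
\end{definition}

These notions are invariant under parabolic rescaling. In this section and the next, $g_i$ is a degenerating sequence and constants may depend on $\Lambda$. By \ref{C1}, \eqref{curv} and \eqref{eb0},
\begin{equation}\label{lip}
|P|\le C,\qquad|b_s|\le1,\qquad|\partial_tb^2|\le C,\qquad-8\beta\le\partial_tb_0^2\le0 .
\end{equation}

Given a far sequence, rescale so that $b(p_i,t_i)=1$. By \eqref{lip}, on a backward parabolic neighborhood of fixed radial size we have $\frac12\le b\le2$, while $b_0\to0$ uniformly in time. So $q\ge\Lambda^{-1}$ there, and the curvature is bounded. By Shi's estimates the warping functions subconverge smoothly on a smaller neighborhood. We call the limit a \emph{far limit}.

Each point of a far limit is itself the limit of a far sequence. Consider a scale-invariant quantity that is bounded on far limits. By a diagonal argument, its infimum over all far limits is attained at the base point of one of them. At that point it has a minimum over a backward parabolic neighborhood.

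\begin{lem}\label{lem:far}
Every far limit is round and satisfies $0\le Y\le1-w^2$ and $\partial_tb^2\le0$. Moreover $Y>0$ wherever $0<|w|<1$.
\end{lem}
\begin{proof}
The infimum of $q$ is at least $\Lambda^{-1}$. If it were less than $1$, then \eqref{eq} would give $\partial_tq>0$ at the minimum. So all far limits are round.

At a negative minimum of $Y$, the right side of the first equation in \eqref{eround} is positive, which is impossible. Hence $Y\ge0$. The same equation excludes $Y=0$ at a point where $0<|w|<1$.

Suppose that $G$ has a negative minimum. By the strong maximum principle it is constant on a backward neighborhood. Then $w\equiv0$ there by \eqref{eround}, so $G=1$, a contradiction. Hence $G\ge0$. The last equation in \eqref{eround} gives $\partial_tb^2\le0$.
\end{proof}

We record a consequence. Suppose that $\K_i(0)=1$, so that $b_0(0)\to0$ and $A_i\to\infty$, and that $b(p_i,0)$ lies between two positive constants. Then for each fixed $A$,
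\begin{equation}\label{world}
b(p_i,0)^2-o(1)\le b(p_i,t)^2\le b(p_i,0)^2+CA\qquad\text{for }t\in[-A,0].
\end{equation}
Indeed, by \eqref{lip} the points $(p_i,t)$ are far as long as $b(p_i,t)\ge\frac12b(p_i,0)$, and then $\partial_tb^2\le o(1)$.

\begin{lem}\label{lem:cyl}
Let $(p_i,t_i)$ be far, with $b(p_i,t_i)=1$. Suppose that $w(\cdot,t_i)\to0$ uniformly on $\{\frac12\le b\le2\}$. Then the flows $g_i(t_i+\tau)$, based at $p_i$, converge smoothly to the shrinking cylinder $a^2=b^2=1-4\tau$. The convergence is uniform for $\tau$ in compact subsets of $(-\infty,\frac14)$, subject to $t_i+\tau\le0$.
\end{lem}
\begin{proof}
Since $|b_s|\le|w|$, we have $b(\cdot,t_i)\to1$ on radial intervals of any fixed length about $p_i$. By \eqref{lip}, for $|\tau|\le c$ the function $b$ stays between fixed positive constants on these intervals, and all these points are far. We obtain a complete round limit on $\R\times\R P^3$ with $b_{ss}\le0$. A positive concave function on $\R$ is constant, so the limit is the shrinking cylinder. Repeat the argument forward and backward, in time steps of size $c(1-4\tau)$.
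\end{proof}

\section{The Bryant scale}\label{sec:bryant}

\begin{prop}\label{prop:bryant}
Let $g_i$ be a degenerating sequence with $\K_i(0)=1$.
\begin{enumerate}[label=(\alph*)]
\item The flows converge, smoothly away from the orbifold point, to the $\Z_2$ quotient of the Bryant soliton whose tip has scalar curvature $24$.
\item $\K_i(t)\to1$ and $V_i(o,t)\to1$, locally uniformly for $t\in(-\infty,0]$.
\item If $p_i\in\Omega$, $b(p_i,0)\to\infty$ and $b(p_i,0)^2/A_i\to0$, then $w(p_i,0)\to0$.
\end{enumerate}
\end{prop}

We first prove this under an extra assumption, which we then remove.

\begin{lem}\label{lem:bryant}
Proposition \ref{prop:bryant} holds if
\begin{equation}\label{star}
\limsup_{i\to\infty}\ \sup_{[-A,0]}\K_i<\infty\qquad\text{for every }A>0.
\end{equation}
\end{lem}
\begin{proof}
\textit{Step 1: the limit.} Use $\xi=s(\cdot,0)$ as radial coordinate. Let $\xi_*\in(0,\infty]$ be the limit of the radial lengths of $\Omega$ at time $0$. By Lemma \ref{lem:core},
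\[
\tfrac12\min(\xi,1)\le b(\xi,0)\le\xi+o(1)\qquad\text{on }\Omega.
\]
By \eqref{world} and Lemma \ref{lem:far}, the flows converge smoothly to an ancient round flow $g_\infty$ on $\{0<\xi<2\xi_*\}$. On the half $\xi\le\xi_*$, its sectional curvatures satisfy
\[
0\le\frac Y{b^2}\le\frac{1-w^2}{b^2}\le2V .
\]
By \eqref{star} they are bounded on compact time intervals. Consequently the metrics $g_\infty(t)$ are uniformly equivalent on such intervals, and $b\to0$ as $\xi\to0$ at every time.

\textit{Step 2: $\xi_*=\infty$.} Suppose not. At time $0$ the limit has $w\ge\frac34$ near $\xi=0$ and $w=0$ at $\xi_*$, so $Y\not\equiv0$. The strong maximum principle for \eqref{eround} gives $Y>0$ everywhere at time $0$. Thus $b_s>0$ on $(0,\xi_*)$ and $b_{ss}(\xi_*)<0$.

Both warping functions of $g_i(0)$ converge smoothly to $b$ away from the tips. Near the tip we have $a_s,w>0$ by Lemma \ref{lem:core}. So $g_i(0)$ is strictly monotone for large $i$, contrary to \ref{C4}.

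\textit{Step 3: the limit is flat or a Bryant soliton.} By \ref{remov}, the double cover of $g_\infty$ extends to a complete ancient flow on $\R^4$. It is locally conformally flat, with non-negative curvature operator. The trace Harnack inequality gives $\partial_tR\ge0$, so its curvature is bounded. By concavity, $0\le w\le1$.

To see that it is $\kappa$-non-collapsed, let $|Rm|\le r^{-2}$ on $B(p,r)$. Consider the outward radial segment of length $r/2$ from $p$. If $b<r/4$ all along it, then $1-w^2\le\frac1{16}$ there, so $b$ increases by more than $r/4$, which is absurd. Thus $b\ge r/4$ at some point of the segment. As $|b_s|\le1$, the ball of radius $r/8$ about that point has volume at least $\kappa r^4$, with $\kappa$ universal.

By the strong maximum principle the flow is flat or has $R>0$. So by \ref{BN} it is flat or a Bryant soliton. In both cases $b\to\infty$ as $\xi\to\infty$, and $V_\infty=(1-w^2)/\big((1+w)b^2\big)$ is continuous up to $\xi=0$. Also $S_\infty=0$.

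\textit{Step 4: $V$ and $S$ converge uniformly across the bubble.} Let $U_i$ be $V_i$ or $S_i$, with limit $U_\infty$. Fix $t_1\le0$, and let $u$ be the value of $U_\infty$ at $\xi=0$, $t=t_1$. For small $r$ consider the region
\[
\{(p,t)\colon p\in\Omega,\ b(p,t)\le r,\ t_1-r\le t\le t_1\}.
\]
By \eqref{star} and \eqref{eVS}, we have $|U_i-u|\le C_1$ and $|(\partial_t-\D)U_i|\le C_1$ there, with $C_1$ independent of $r$ and $i$. Lemma \ref{lem:core} gives $a_s,w>0$ there, so $(\partial_t-\D)b^2\le-4$ by \eqref{eb}. On the side $\{b=r\}$ we have $|U_i-u|\le\eta(r)$ for large $i$, where $\eta(r)\to0$ as $r\to0$. The function
\[
\Psi=\eta(r)+C_1(r^2-b^2)+C_1e^{-(t-t_1+r)/r^2}\Big(2-\frac{b^2}{r^2}\Big)
\]
satisfies $(\partial_t-\D)\Psi\ge4C_1$, and $\Psi\ge|U_i-u|$ on the parabolic boundary. Therefore
\[
|U_i-u|\le\eta(r)+C_1r^2+2C_1e^{-1/r}\qquad\text{on }\{b\le r\}\text{ at time }t_1 .
\]
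This estimate is locally uniform in $t_1$. So $V_i\to V_\infty$ and $S_i\to0$ uniformly on bounded sets of $(\xi,t)$, including the tip.

\textit{Step 5: proof of (a) and (b).} We have $V\le2b^{-2}$, and $|S|\le Cb^{-2}$ on $\{b\ge2b_0\}$. So $b\le C$ wherever $\max(V_i,|S_i|)\ge\frac12$. By \ref{C3}, and since $b\to\infty$ as $\xi\to\infty$ in the limit, such points have bounded $\xi$, locally uniformly in time.

As $\K_i(0)=1$, Step 4 now gives $\sup V_\infty(\cdot,0)=1$. Hence the limit is not flat, and is a Bryant soliton.

On the soliton $V_\infty$ is transported by diffeomorphisms, so $\partial_tV_\infty=0$ at its critical points. There \eqref{eVS} gives $\D V_\infty=-(4+2w)V_\infty^2<0$. So every critical point, the tip included, is a strict local maximum in $s$, and $V_\infty$ is decreasing in $s$. Thus $V_\infty=1$ at the tip at all times, and the sectional curvatures there equal $2$. This proves (a). Part (b) follows from Step 4 and the first paragraph of this step.

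\textit{Step 6: proof of (c).} Fix $\eta\in(0,1)$. On the Bryant soliton $w\to0$ at infinity. So for large $i$ there is $p_i'\le p_i$ with $b\ge1$ and $w<\eta$ at time $0$. Between $p_i'$ and $p_i$ we have $1\le b\le\Lambda b(p_i,0)$, by Lemma \ref{lem:core}(1) and \ref{C3}. So all these points are far.

By Lemma \ref{lem:far}, for large $i$ we have $w_s<0$ at each of these points where $w=\eta$. Therefore $w(p_i,0)\le\eta$.

Suppose that $w(p_i,0)<-\eta$ for infinitely many $i$. This can only happen on $\hM$. Since $w=0$ on the equator, there is a first point beyond $p_i$ at which $w=-\eta$. There $w_s\ge0$ and $1\le b\le b(p_i,0)$. These points are far, and again Lemma \ref{lem:far} is contradicted.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bryant}]
We show that \eqref{star} always holds. The idea, also used in \cite[\S12]{App}, is that a region which was cylindrical remains so.

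Suppose that $\sup_{[-A,0]}\K_i\to\infty$. Choose $t_i\in[-A-1,0]$ at which $(t+A+1)\K_i(t)$ is at least half of its supremum over this interval. Then $(t_i+A+1)\K_i(t_i)\to\infty$, and
\[
\K_i\le4\K_i(t_i)\qquad\text{on }[t_i-\tfrac12(t_i+A+1),\,t_i].
\]
Restrict the flows to $[-A_i,t_i]$ and rescale them by $\K_i(t_i)$. The result is a degenerating sequence that satisfies \eqref{star}, so (c) applies to it. In the original scale this says that $w(\cdot,t_i)\to0$ uniformly wherever $b$ lies between two fixed positive constants.

Take $p_i\in\Omega$ with $b(p_i,0)=\frac14$. Then $w(p_i,0)\ge\frac{15}{16}$. By \eqref{world}, $\frac15\le b(p_i,t)\le C$ on $[-A-1,0]$. Lemma \ref{lem:cyl} applies at $(p_i,t_i)$. Since $b(p_i,t)\ge\frac15$, the convergence to a cylinder persists up to time $0$. Hence $w(p_i,0)\to0$, a contradiction.
\end{proof}

\section{Discussion of blow-up limits}\label{sec:limits}

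\begin{thm}\label{thm:structure}
Let $g(t)$, $t\in[t_1,T)$, $T<\infty$, be $\Lambda$-controlled. Suppose that $b_0\to0$ and $\beta\to0$ as $t\to T$, and that $\sup b^2\ge4(T-t)$. Then all conclusions of Theorem \ref{thm:limits} hold.
\end{thm}
\begin{proof}
Put $\ell=\K^{-1/2}$. Since $\partial_t\log b_0\ge-4\K$ and $b_0\to0$, we have $\liminf_{t\to T}\ell=0$. Suppose that $t_i\to T$ and $\ell(t_i)\to0$, and choose $h_i\to0$ with $h_i/\ell(t_i)^2\to\infty$. Then the restrictions of $g$ to $[t_i-h_i,t_i]$ form a degenerating sequence.

So by Proposition \ref{prop:bryant}(b), for each $\eta\in(0,\frac12)$ there is $\delta>0$ such that
\[
\ell^2\le(1+\eta)\ell(t)^2\ \text{ on }[t-\ell(t)^2,t]\qquad\text{whenever }T-t<\delta\text{ and }\ell(t)^2<\delta .
\]
Take $t^0$ near $T$ with $\ell(t^0)^2<\delta/2$, and define $t^{j+1}=t^j-\ell(t^j)^2$. The steps are bounded below, because $\ell\ge b_0(t^0)$ at earlier times. By induction,
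\[
\ell(t^j)^2\le\ell(t^0)^2+\eta(t^0-t^j)<\delta\qquad\text{as long as }T-t^j<\delta.
\]
Letting $t^0\to T$ with $\ell(t^0)\to0$, we get $\ell(t)^2\le2\eta(T-t)$ for $T-t<\delta$. Hence $\ell^2=o(T-t)$.

Proposition \ref{prop:bryant} therefore applies along every sequence $t_i\to T$, and gives $V(o,t)/\K(t)\to1$. By \eqref{eb0}, $\lambda^{-2}=V(o)$. So $\lambda/\ell\to1$, and it follows that $b_0/\lambda\to0$ and $\lambda^2/(T-t)\to0$. In particular,
\[
-(T-t)\,\partial_t\log b_0\to\infty .
\]
Integrating shows that $b_0=o((T-t)^N)$ for every $N$. Finally $R_{2323}(o)=4b_0^{-2}$ and $|Rm|\le\Lambda b_0^{-2}$, which proves the curvature statement.

We turn to the four cases.

(i) Rescale by $b_0(t_i)^{-2}$. On compact time intervals $b_0\to1$ by \eqref{lip}, $\K\to0$, and the curvature is bounded. Lemma \ref{lem:core}(2) rules out collapse and shows that $p_i$ stays at bounded distance from $o$. So the flows subconverge smoothly. The limit has $V=S=0$, and is the stationary Eguchi--Hanson metric.

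(ii) By Proposition \ref{prop:bryant}(b), after rescaling by $r_i^{-2}$ we have $\K\to0$ on compact time intervals. Also $b_0\to0$ there. Wherever $b$ lies between positive constants, $w\ge1-\K b^2$ and Lemma \ref{lem:core}(2) give $w\to1$ and $q\to1$. The limit is the flat cone.

(iii) This is Proposition \ref{prop:bryant}(a). Condition \ref{C3} keeps $p_i$ at bounded rescaled distance from the tip.

(iv) Choose $h_i\to0$ with $h_i/r_i^2\to\infty$. Then apply Proposition \ref{prop:bryant}(c) and Lemma \ref{lem:cyl}.

For the last assertion, note that $b(\cdot,t)$ takes every value in $[b_0(t),2\sqrt{T-t})$. Since $b_0/\lambda\to0$ and $\lambda/\sqrt{T-t}\to0$, each case is realized along every sequence $t_i\to T$. In (iv) we may take $r_i^2=(4-1/i)(T-t_i)$.
\end{proof}

\section{An Eguchi--Hanson singularity on $S^2\times S^2$}\label{sec:closed}

We first show that a sufficiently thin neck cannot disappear. The argument uses the decrease of the area of a stable minimal hypersurface, as in \cite{Ham95}.

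\begin{lem}[Thin necks persist]\label{lem:pinch}
For every $\Lambda$ there is $\delta\in(0,\frac12)$ with the following property. Let $g(t)$ be a maximal flow on $\hM$ with $q\le1$ and $|w|\le1$. Let $p\le p'$ in $\Omega$, and let $Z$ be the closed region between the orbit of $p$ and its mirror image. Suppose that at some time $t_1$, with $r=b(p)$ and $\rho=b(p')$,
\begin{equation}\label{neck}
\rho<\delta r,\qquad|Rm|<\Lambda r^{-2}\text{ on }\overline B(p,r/2),\qquad q>\tfrac12\text{ on }Z,\qquad R>-\rho^{-2}\text{ on }\hM .
\end{equation}
Then $g(t)$ is not strictly monotone at any time.
\end{lem}
\begin{proof}
By Lemma \ref{lem:pres}(3), the flow is not strictly monotone at any $t\le t_1$.

Let $\A=ab^2$. At time $t_1$, \eqref{curv} bounds $P$, and hence $a_s$, on $B(p,r/2)$. So $a$ and $b$ are comparable to $r$ on $B(p,cr)$, and this ball has volume at least $cr^4$. By \ref{pseudo} there is $\tau=\tau(\Lambda)>0$ such that
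\[
q(p,t)\ge\tfrac14,\qquad\A(p,t)\ge\tfrac14r^3\qquad\text{for }t\in[t_1,t_1+\tau r^2]\cap[t_1,T).
\]
During this time $q\ge\frac14$ on $Z$ by \eqref{eq}. The bound $R\ge-\rho^{-2}$ is preserved as well.

Let $\mu(t)=\min_Z\A$, so that $\mu(t_1)\le\rho^3$. While $\mu\le\rho^3$, the minimum is attained in the interior of $Z$. At a minimum point $b^3\le2\mu$, and hence $b^2\le2\mu^{2/3}$. By \eqref{area} in Appendix \ref{app},
\[
\partial_t\log\A\le-\frac3{b^2}-\frac R2\le-\frac32\mu^{-2/3}+\frac12\rho^{-2}\le-\mu^{-2/3}
\]
there. So $\mu^{2/3}$ decreases at rate at least $\frac23$.

Choose $\delta$ with $\frac32\delta^2<\tau$. Then $T\le t_1+\frac32\rho^2$, and $\mu(t)<\A(p,t)$ for all $t\in[t_1,T)$. Thus $\A$ is never increasing along $\Omega$.
\end{proof}

\subsection{The initial metrics}
Choose smooth functions $h_0,h_1$ on $[0,8]$ that extend evenly across $8$, satisfy $|h_j'|\le1$, and equal $r$ for $r\in[0,3]$. We require that
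\[
h_0'>0\text{ on }[0,8),\qquad h_0''(8)<0,\qquad h_1>0\text{ on }(0,8),\qquad h_1(8)=0 .
\]
For $\sigma\in[0,1)$ put $h_\sigma=(1-\sigma)h_0+\sigma h_1$. Let $\chi(r)\in[0,1]$ be a smooth cutoff equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. For small $\epsilon>0$ define a metric on $\Omega=\{\epsilon\le r\le8\}$ by
\[
g^{\epsilon,\sigma}=\frac{dr^2}{q}+q\,h_\sigma^2\,\omega\otimes\omega+h_\sigma^2\,\pi^*g_{FS},\qquad q=1-\chi(r)\frac{\epsilon^4}{r^4},
\]
and extend it to $\hM$ by reflection.

For $r\le1$ this is the Eguchi--Hanson metric with $b_0=\epsilon$. For $1\le r\le3$ it differs from the flat cone by $O(\epsilon^4)$ in every $C^m$ norm. For $r\ge2$ it is round. Moreover $w=h_\sigma'$ everywhere on $\Omega$. Consequently, for small $\epsilon$,
\begin{equation}\label{init}
q\le1,\qquad|w|\le1,\qquad|P|\le2,\qquad b\le8,
\end{equation}
and $g^{\epsilon,0}$ is strictly monotone.

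The equator has radius $\rho=(1-\sigma)h_0(8)$. On $[3,8]$ we have $h_\sigma\ge3(1-\sigma)$, and therefore
\[
R\ge-6|h_\sigma''|/h_\sigma-C\epsilon^4\ge-C/\rho\qquad\text{on }\hM,
\]
with $C$ independent of $\sigma$ and $\epsilon$. Fix $\sigma_1$ so close to $1$ that, for all small $\epsilon$, the metric $g^{\epsilon,\sigma_1}$ satisfies \eqref{neck} with $\Lambda=1$, with $p$ on $\{r=2\}$ and $p'$ on the equator. From now on $\sigma\in[0,\sigma_1]$, and constants are independent of $\sigma$ and of small $\epsilon$.

By Lemma \ref{lem:pres}, the bounds \eqref{init} persist along the flows $g^{\epsilon,\sigma}(t)$, and $b_0\le\epsilon$. We claim that there are $t_0,C_0>0$ such that
\begin{equation}\label{short}
\K(t)\le C_0\qquad\text{for }t\le t_0,\text{ as long as the flow exists.}
\end{equation}
Initially $\K\le C$. By \ref{pseudo} the curvature on the equator is bounded for a uniform time. So $V=b^{-2}$ and $S=2E/a^2$ are bounded there. When $\K$ exceeds these boundary values, \eqref{eVS} and the maximum principle give $\K'\le10\K^2$. This proves \eqref{short}.

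\subsection{The threshold flow}
Let $B_\epsilon$ be the set of $\sigma\in[0,\sigma_1]$ for which $g^{\epsilon,\sigma}(t)$ is strictly monotone at some time. It is open by continuous dependence. It contains $0$, and by Lemma \ref{lem:pinch} it does not contain $\sigma_1$. Let $\sigma_\epsilon$ be the least element of its complement, and put $g^\epsilon(t)=g^{\epsilon,\sigma_\epsilon}(t)$. This flow has two properties.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} It is never strictly monotone.
\item\label{T2} It never satisfies \eqref{neck}, for any $\Lambda$ and the corresponding $\delta$.
\end{enumerate}
For \ref{T2}, note that \eqref{neck} is an open condition. If it held, it would hold for parameters slightly below $\sigma_\epsilon$, and these lie in $B_\epsilon$.

\begin{lem}\label{lem:boot}
There is a constant $\Lambda$ such that, for all sufficiently small $\epsilon$, the flow $g^\epsilon$ satisfies $\K b_0<1$ throughout its existence and is $\Lambda$-controlled for $t\ge t_0/2$.
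\end{lem}
\begin{proof}
Initially $\K b_0\le C_0\epsilon<1$. Consider any interval $[0,t']$ on which $\K b_0\le1$. There $\beta\le b_0\le\epsilon$. Initially $q\ge\frac78$ on $\{b\ge2b_0\}$, and by Lemma \ref{lem:core}(3) this persists. So \ref{C2} holds. Theorem \ref{thm:curv} and $b\le8$ give \ref{C1} for $t\ge t_0/2$, with a uniform constant $\Lambda_1$. Condition \ref{C4} is \ref{T1}.

To verify \ref{C3}, suppose that $p\le p'$ and $b(p')<\delta'b(p)$ at a time $t\ge t_0/2$, where $\delta'<\frac12$. Then $b(p)>2b_0$. By Lemma \ref{lem:core}, $b\ge2b_0$ and hence $q\ge\frac78$ on all of $Z$. On $\overline B(p,b(p)/2)$ we have $|Rm|\le4\Lambda_1b(p)^{-2}$. Moreover $R\ge-2/t\ge-4/t_0$, while $b(p')\le8\delta'$. If $\delta'$ is small in terms of $\Lambda_1$ and $t_0$, then \eqref{neck} holds with constant $5\Lambda_1$, contrary to \ref{T2}. This proves \ref{C3} with a uniform constant.

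Now suppose that, along a sequence $\epsilon\to0$, the product $\K b_0$ reaches $1$ at a first time $t_\epsilon$. Then $\K(t_\epsilon)\ge1/\epsilon$, so $t_\epsilon>t_0$ by \eqref{short}. By the above, the flows on $[t_0/2,t_\epsilon]$ form a degenerating sequence. Put $t'_\epsilon=t_\epsilon-1/\K(t_\epsilon)$. Proposition \ref{prop:bryant}(b) and \eqref{eb0} give
\[
\frac{\K(t_\epsilon')}{\K(t_\epsilon)}\to1,\qquad\frac{b_0(t_\epsilon')}{b_0(t_\epsilon)}\to e^4 .
\]
So $\K b_0>1$ at the earlier time $t_\epsilon'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}, and of Theorem \ref{thm:limits} on $\hM$]
Fix $\epsilon$ as in Lemma \ref{lem:boot} and let $g=g^\epsilon$. By Lemma \ref{lem:pres}, $T<\infty$ and $b_0$ is non-increasing. We have $b\ge b_0$ by Lemma \ref{lem:core}. If $b_0$ were bounded below, Theorem \ref{thm:curv} would bound the curvature up to time $T$, and the flow would extend. Hence $b_0\to0$.

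It follows that $\beta<b_0\to0$. Also $\K$ is unbounded by \eqref{eb0}, so $T>t_0$ by \eqref{short}. Theorem \ref{thm:structure} now applies. Theorem \ref{thm:closed} is its case (i) with $p_i=o$, together with the curvature statement.
\end{proof}

\section{Appleton's flows}\label{sec:noncompact}

\begin{proof}[Proof of Theorem \ref{thm:limits} on $M_2$]
Conditions \ref{C1}, \ref{C3} and \ref{C4} follow from \ref{Aflow} and the definition of $\mathcal I$. Since $b$ is bounded, $\K>0$.

Fix $N$. By \ref{Aflow}, $b_0^2V$ and $b_0^2S$ tend to zero uniformly on $\{s\le Nb_0\}$. On the Eguchi--Hanson space $a\ge s$, and along our flow $a$ is increasing in $s$. So $a\ge Nb_0/2$ on $\{s\ge Nb_0\}$ at late times. There $|V|,|S|\le Ca^{-2}\le4C(Nb_0)^{-2}$. As $N$ is arbitrary, $\beta\to0$.

Choose $t_1$ such that $\beta\le\frac1{128}$ on $[t_1,T)$. At time $t_1$ the function $q$ has a positive lower bound on $\{b\ge2b_0\}$, because $a$ is increasing and $b$ is bounded. Lemma \ref{lem:core}(3) then gives \ref{C2}. Now apply Lemma \ref{lem:pres} and Theorem \ref{thm:structure}.
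\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $b_\infty(t)=\sup b(\cdot,t)$, which is non-increasing by \eqref{eb}. Suppose that $b_\infty\not\to0$. Since $|\partial_tb^2|\le C$, there is a point at which $b$ stays bounded below up to time $T$. Let $p_1$ lie beyond it. By the curvature bound, the flow extends smoothly to time $T$ near $p_1$.

The strong maximum principle for \eqref{eas} gives $a_s>0$ at positive times, including time $T$ near $p_1$. Then \eqref{ew} shows that $w$ cannot vanish there either. So for some small $\theta\in(0,1)$, with $m=\theta^2/4$, the inequalities
\begin{equation}\label{cone}
w>m,\qquad a_s>m+\theta E
\end{equation}
hold on $\{p\le p_1\}$ at time $T/2$, and at $p_1$ for all later times.

We claim that \eqref{cone} persists on $\{p\le p_1\}$. Consider a first point of failure. If $w=m$ there, the reaction term in \eqref{ew} is positive because $a_s\ge m$. This is impossible. So $a_s=m+\theta E$ there, and the point is not on the tip, where $a_s=k$. By \eqref{eas} and \eqref{eq},
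\[
0\ge(\partial_t-L)(a_s-\theta E)=\frac q{b^2}\Phi,\qquad\Phi=8qw-(6+2w^2)a_s+\theta\big(4w(a_s-qw)+8E\big).
\]
For fixed $q$ and $a_s=m+\theta E$, the expression $\Phi$ is concave in $w\in[m,1]$. Its values at the endpoints are
\begin{align*}
\Phi(m)&=2m(1-m^2)+E\big(2\theta-2\theta^2+4\theta^2m+2\theta m^2\big)>0,\\
\Phi(1)&=q(8-4\theta)(1-m)+E(2\theta^2+\theta^3)>0 .
\end{align*}
This contradiction proves the claim. Thus $w\ge m$ and $a_s\ge m$ wherever $b$ is sufficiently small.

If $k=2$, this contradicts the occurrence of the cylinder in Theorem \ref{thm:limits}. If $k\ge3$, the two bounds pass to the ancient limit in \ref{Aflow}. On that limit \ref{Aanc} gives $3a_s\ge2qw$, so $2a_s-qw\ge m/2$. Suppose that $\inf w<1$ on this ancient flow. By \ref{Aanc} the infimum is attained in a further local limit, and this contradicts \eqref{ew}. So $w\equiv1$. By \eqref{eb0} we get $\partial_tb_0^2=4k-8>0$, which is impossible for an ancient flow. We conclude that $b_\infty\to0$.

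Since $\partial_t\log b$ is a component of $-Ric$, the curvature is unbounded in time at every point.

Finally, $a$ and $b$ are bounded and monotone in $s$. So as the base point tends to infinity, the flow converges on compact subsets of $(0,T)$ to a flow on $\R\times S^3/\Z_k$ whose warping functions do not depend on $s$. Its coefficients $b_\infty$ and $q_\infty>0$ satisfy
\[
(b_\infty^2)'=-8+4q_\infty,\qquad q_\infty'=8q_\infty(1-q_\infty)/b_\infty^2 .
\]
As $b_\infty\to0$, we have $b_\infty^2\le8(T-t)$. Hence $\int^Tb_\infty^{-2}dt=\infty$, so $q_\infty\to1$ and $b_\infty^2/(T-t)\to4$. Given $t_i\to T$, choose $p_i$ tending to infinity fast enough. Then the rescalings by $(T-t_i)^{-1}$ at $(p_i,t_i)$ converge to the round shrinking cylinder.
\end{proof}

\appendix
\section{Computations}\label{app}
For the metric \eqref{metric}, the Ricci flow is
\[
\partial_ta=a_{ss}+2\frac{a_sb_s}b-2\frac{a^3}{b^4},\qquad\partial_tb=b_{ss}+\frac{a_sb_s}a+\frac{b_s^2}b-\frac4b+2\frac{a^2}{b^3},
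\]
with $[\partial_t,\partial_s]=-(a_{ss}/a+2b_{ss}/b)\partial_s$. Equations \eqref{eb} follow directly, and \eqref{eb0} follows by letting $s\to0$. Equations \eqref{eas}--\eqref{eq}, \eqref{ew} and \eqref{eround} are derived in \cite[\S5 and Appendix A]{App}, where $Qb_s=qw$, $y/Q=w-1$ and $T_{F_1}=G$. Subtracting \eqref{eqw} from \eqref{eas} gives \eqref{eP}.

To obtain \eqref{eVS}, put $\nu=q(1-w)=a^2V$ and $T_2=2E-P=a^2S$. Take linear combinations of \eqref{eqw}--\eqref{eP} and use $4-3w-w^3=(1-w)(4+w+w^2)$. This gives
\begin{align*}
(\partial_t-L)\nu&=\frac{\nu}{b^2}\big[4T_2-2qw(1+w)\big],\\
(\partial_t-L)T_2&=\frac q{b^2}\big[4E(1-w)^2-2(w^2-4w+5)T_2\big].
\end{align*}
Also $(\partial_t-L)a^2=-4q^2$. Since $\D=L+4(a_s/a)\partial_s$, every function $\phi$ satisfies
\[
(\partial_t-\D)\frac\phi{a^2}=\frac{(\partial_t-L)\phi}{a^2}+\frac{4q}{b^2}\,\frac\phi{a^2}.
\]
Apply this to $\nu$ and $T_2$. The factorizations $2-w-w^2=(1-w)(2+w)$ and $w^2-4w+3=(1-w)(3-w)$ then yield \eqref{eVS}.

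Lastly, let $\A=ab^2$, $H=\A_s/\A$ and $R_\Sigma=(8-2q)/b^2$. Then
\[
\partial_t\log\A=H_s+H^2-R_\Sigma,\qquad R=R_\Sigma-2H_s-H^2-\frac{a_s^2}{a^2}-2\frac{b_s^2}{b^2}.
\]
At a critical point of $\A$ we have $H=0$, so $H_s\le\frac12(R_\Sigma-R)$. If $q\le1$, it follows that
\begin{equation}\label{area}
\partial_t\log\A\le-\frac{R_\Sigma}2-\frac R2\le-\frac3{b^2}-\frac R2 .
\end{equation}

\end{document}
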